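\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,xcolor}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue!50!black,citecolor=blue!50!black,urlcolor=blue!50!black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathsf P}
\newcommand{\FO}{\mathsf{FO}}
\newcommand{\AC}{\mathsf{AC}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bw}{\mathbf w}
\newcommand{\Read}{\mathrm{Read}}
\newcommand{\Res}{\mathrm{Res}}
\DeclareMathOperator{\pr}{pr}
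\DeclareMathOperator{\lcm}{lcm}

\title[Multiplication from addition and primality]{Addition and Primality Define Multiplication\\ with Bounded Quantifiers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the relation $xy=z$ can be defined from addition and a predicate for the primes by a first-order formula in which every quantifier is bounded by $z$. Consequently, the bounded formulas of Presburger arithmetic with primes define exactly the rudimentary relations, and first-order logic with built-in addition and primality captures uniform $\AC^0$. The proof is unconditional. It applies to every set of primes of positive lower relative density, and this density hypothesis is sharp. Bateman, Jockusch and Woods derived a definition with unbounded quantifiers from Dickson's conjecture, and Nieuwveld recently proved undecidability without it. Our main tool is a sieve lemma: for a positive proportion of $n\le N$, the pattern formed by the primes in $(n,n+(\log N)^C]$ reveals the residues of $n$ modulo enough small primes to determine $n$.
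\end{abstract}

\maketitle

\section{Introduction}

Multiplication is not definable in Presburger arithmetic $\FO(\N;+)$, but it becomes definable once a predicate for the squares or for coprimality is added; B\`es~\cite{Bes} surveys results of this kind. In both examples more is true. Call a formula \emph{bounded} if each of its quantifiers has the form $\exists u\le t$ or $\forall u\le t$ for a term $t$ not involving $u$. (We always allow the symbols $0$, $1$ and $\le$.) Multiplication has a bounded definition from addition and the squares, see~\cite[\S3]{Sch}, and, by a theorem of Woods~\cite{Woo}, from order and coprimality. This stronger notion is the relevant one in weak arithmetic and in finite model theory, where one cannot search arbitrarily far for a witness. We study it for the predicate $\PP$ of primes. Can a first-order formula recognise that $xy=z$ if it may only add numbers up to $z$ and test them for primality?

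Earlier work concerns unbounded formulas. Dickson's conjecture asserts that finitely many integer linear forms $a_in+b_i$ with $a_i\ge1$ are simultaneously prime infinitely often, unless some prime divides their product for every $n$. Assuming it, Bateman, Jockusch and Woods~\cite{BJW} defined multiplication in $\langle\N;+,\PP\rangle$, and Boffa~\cite{Bof} did the same with the primes of a fixed reduced residue class. Very recently, Nieuwveld~\cite{Nie} proved with no hypothesis that $\FO(\N;+,\PP)$ is undecidable, by combining the method of Karimov, Nieuwveld and Ouaknine~\cite{KNO} with work of Hildebrand and Maier~\cite{HM} on prime gaps. He also defined multiplication from addition and the function $\pr$ that enumerates the primes, and he left open the case of the predicate. Each of these arguments waits for a prescribed configuration of primes to occur somewhere in $\N$, so none gives a bounded definition. To our knowledge, the following was not known even under Dickson's conjecture.

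\begin{theorem}\label{thm:primes}
There is a formula $\mu(x,y,z)$, all of whose quantifiers are bounded by $z$, that holds in $\langle\N;+,\PP\rangle$ if and only if $xy=z$.
\end{theorem}

As $\PP$ is definable from $\pr$, this contains both main theorems of~\cite{Nie}. Its real content is the bound on the quantifiers, which determines the expressive power of addition and primality exactly. Recall that a relation on $\N$ is \emph{rudimentary}, or $\Delta_0$, if it has a bounded definition in $\langle\N;+,\times\rangle$. With numbers written in binary, these are the relations in the linear-time hierarchy~\cite{Wra}. We write $\FO[+,\PP]$ for first-order logic on finite ordered structures with built-in addition and primality, and similarly $\FO[+,\times]$.

\begin{corollary}\label{cor:classes}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item A relation has a bounded definition in $\langle\N;+,\PP\rangle$ if and only if it is rudimentary.
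\item The logics $\FO[+,\PP]$ and $\FO[+,\times]$ are equally expressive. In particular, the languages definable in $\FO[+,\PP]$ are exactly those in $\mathsf{DLOGTIME}$-uniform $\AC^0$.
\end{enumerate}
\end{corollary}

Goldbach's conjecture has the form $\forall n\,\psi(n)$, where $\psi$ is a bounded formula of $\langle\N;+,\PP\rangle$. By~(a), every rudimentary set is the set of counterexamples to a statement of this form.

Theorem~\ref{thm:primes} survives the removal of most of the primes. Call $A\subseteq\PP$ \emph{dense} if there is $\delta\in(0,1)$ such that
\begin{equation}\label{eq:dense}
\#\{a\in A:a\le N\}\ge\frac{\delta N}{\log N}\qquad\text{for all large }N.
\end{equation}
Let $\cA_N$ be the structure with domain $\{0,\dots,N\}$, the graph of addition, and the predicate $A$.

\begin{theorem}\label{thm:dense}
For every dense $A\subseteq\PP$, a single formula defines the relation $xy=z$ in all the structures $\cA_N$. Hence Theorem~\ref{thm:primes} holds with $A$ in place of $\PP$.
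\end{theorem}

The set $\PP$ is dense by Chebyshev's estimate, so Theorem~\ref{thm:primes} is a special case. The order of magnitude in~\eqref{eq:dense} cannot be lowered.

\begin{proposition}\label{prop:sharp}
Let $\xi(N)$ tend to infinity, however slowly. There is a set $A\subseteq\PP$ with at least $N/(\xi(N)\log N)$ elements up to $N$, for all large $N$, such that multiplication has no bounded definition in $\langle\N;+,A\rangle$.
\end{proposition}

\subsection*{Intuition of the proof.}
One might try to make the arguments of~\cite{BJW,Nie} quantitative. Their common plan is to find a copy of a prescribed finite pattern among the primes and to use its location as a parameter. But a formula with $j$ parameters defines at most $(N+1)^j$ subsets of $\cA_N$. A method that encodes arbitrary patterns therefore stops at patterns of length $O(\log N)$, whatever we know about primes. We have to multiply numbers that are exponentially larger.

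We instead use the way in which the primes fail to be random. For $n,L\in\N$, define the \emph{window}
\[
W_L(n)=\{1\le h\le L:n+h\in A\}.
\]
If $p\le n$ is prime, then $W_L(n)$ avoids the class $-n$ modulo $p$. Say that $W_L(n)$ \emph{reveals} $p$ if it meets exactly $p-1$ classes modulo $p$. In that case we can find $n\bmod p$ by looking for the missing class, and this only requires arithmetic on numbers up to $L$. If $L$ can be a power of $\log N$ and enough primes are revealed, then the Chinese remainder theorem reduces multiplication up to $N$ to multiplication up to $L$.

It is hopeless to prove that all such windows reveal a given $p$: even under the Riemann hypothesis they are not all known to be non-empty. Two observations remove this obstacle. First, residues are additive, so a positive proportion of the windows suffices. Secondly, we are free to choose the moduli. Each prime $p$ that is not revealed gives an additional class to sieve out, which improves the upper bound for the size of the window by a factor $1-1/p$. Since the sieve bound is already correct on average up to a constant, this cannot happen for too many $p$.

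\begin{lemma}[Window lemma]\label{lem:window}
Let $A\subseteq\PP$ be dense. There are $C\ge1$ and $\eta\in(0,1)$ such that the following holds for all large $N$, with $L=\lfloor(\log N)^C\rfloor$. There are at least $(\log N)^2$ primes $p\le\sqrt L$, each of which is revealed by $W_L(n)$ for at least $\eta N$ integers $n\in[L,N-L]$.
\end{lemma}

Each use of this lemma gains an exponential. It is therefore enough to start from multiplication on an extremely short interval, and there the encoding of patterns does work.

\begin{lemma}[Subset lemma]\label{lem:subset}
Let $A\subseteq\PP$ be dense. There are $\beta\in(0,1)$ and a formula $\chi(x;\bw)$ such that the following holds for all large $N$, with $M=2\lfloor\sqrt{\log\log N}\rfloor$. There is a set $E\subseteq[1,M]$ with $\#E\ge\beta M$, every subset of which is defined in $\cA_N$ by $\chi(x;\bw)$ for some value of $\bw$.
\end{lemma}

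Section~\ref{sec:logic} deduces Theorem~\ref{thm:dense} from the two lemmas, and Section~\ref{sec:classes} proves Corollary~\ref{cor:classes} and Proposition~\ref{prop:sharp}. The lemmas are proved in Sections~\ref{sec:window} and~\ref{sec:subset}.

\section{From windows to multiplication}\label{sec:logic}

In this section we fix a dense set $A$ and take Lemmas~\ref{lem:window} and~\ref{lem:subset} for granted. Order and the constants $0$ and $1$ are definable in $\cA_N$ for $N\ge1$.

Let $m=m(N)\le N$ be integer-valued. We say that \emph{multiplication is definable up to $m$} if there is one formula $\theta(x,y,z;\bw)$ such that, for every large $N$, some value of $\bw$ makes it define
\[
\{(x,y,z)\in[0,m]^3:xy=z\}
\]
in $\cA_N$. The parameters may depend on $N$ in any way, so quantities such as $m$, $L$ and $M$ can be used freely in formulas. In particular, the property passes from $m$ to any smaller function. We remove the parameters at the end.

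\subsection{Multiplying very small numbers}

We need Schnirelmann's theorem~\cite[Chapter~7]{Nat}: for each $\alpha>0$ there is $s$ such that, if $0\in B\subseteq\N$ and $\#(B\cap[1,y])\ge\alpha y$ for all integers $y\ge1$, then every natural number is a sum of $s$ elements of $B$.

\begin{lemma}\label{lem:cover}
For each $\eta\in(0,1)$ there is $s=s(\eta)$ with the following property. If $M\ge1$ and $E\subseteq\{0,\dots,M\}$ has at least $\eta M$ elements, then every integer in $[0,M]$ is a sum of $s$ numbers, each of which is $0$, $1$, or a non-negative difference of two elements of $E$.
\end{lemma}

\begin{proof}
Let $B$ consist of the permitted summands and all integers greater than $M$. For $1\le y\le M$, the set $\{0,\dots,M\}$ is covered by at most $2M/y$ blocks of $y$ consecutive integers. One block contains $j\ge\eta y/2$ elements of $E$. Subtracting the least of them from the others, and recalling that $1\in B$, we get
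\[
\#(B\cap[1,y])\ge\max(1,j-1)\ge\eta y/4.
\]
The bound $\eta y/4$ then holds for $y>M$ as well, so Schnirelmann's theorem applies. A representation of a number in $[0,M]$ uses no summand greater than $M$.
\end{proof}

As in~\cite{BJW}, we now guess a finite set by means of parameters and verify the guess with a recurrence.

\begin{proposition}\label{prop:base}
Multiplication is definable up to $m=\lfloor(\log\log N)^{1/5}\rfloor$.
\end{proposition}

\begin{proof}
Take $\beta$, $\chi$, $M$ and $E$ from Lemma~\ref{lem:subset}, and let $s=s(\beta)$. Let $\psi(x;a,\bw)$ state that $x\le M$ and that $x$ is a sum of $s$ numbers, each of which is $0$, $a$, or a non-negative difference of two numbers satisfying $\chi(\,\cdot\,;\bw)$.

Let $1\le a\le M$. Some residue class modulo $a$ contains at least $\beta M/a$ elements of $E$. These form a set $r+aE'$ with $0\le r<a$ and $E'\subseteq[0,\lfloor M/a\rfloor]$. Choose $\bw$ so that $\chi$ defines this set. By Lemma~\ref{lem:cover} applied to $E'$, the formula $\psi(x;a,\bw)$ then defines the set of multiples of $a$ in $[0,M]$.

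For an arbitrary $\bw$, the formula $\psi(x;a,\bw)$ defines this set of multiples if and only if
\begin{equation}\label{eq:multiples}
\forall x\le M\ \Big[\psi(x;a,\bw)\leftrightarrow\big(x=0\vee(x\ge a\wedge\psi(x-a;a,\bw))\big)\Big].
\end{equation}
Hence, for $b\le M$, we have $a\mid b$ if and only if some $\bw$ satisfies both~\eqref{eq:multiples} and $\psi(b;a,\bw)$. This defines divisibility on $[1,M]$.

The remaining step is classical, compare~\cite{Rob}. For large $N$ we have $4m^2+2m\le M$. For $1\le x\le 2m$ we can therefore define $x^2+x$ as the least positive common multiple of $x$ and $x+1$. This gives squaring on $[0,2m]$, and the identity $2xy=(x+y)^2-x^2-y^2$ gives multiplication on $[0,m]$.
\end{proof}

\subsection{Gaining an exponential}

Computing with large numbers through their residues modulo small primes is a standard device in circuit complexity; see~\cite{HAB}. The window lemma gives us access to these residues. Let $C$ and $\eta$ be its constants.

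\begin{proposition}\label{prop:lift}
Suppose that $m=m(N)\le N$ tends to infinity, and put $L=\lfloor(\log m)^C\rfloor$. If multiplication is definable up to $L$, then it is definable up to $m$.
\end{proposition}

\begin{proof}
Call $p$ a \emph{modulus} if $p$ is prime and $p^2\le L$. Using multiplication up to $L$, we can define the set of moduli, the remainder of any $h\le L$ on division by a modulus $p$, and the ring operations of $\Z/p\Z$ on $\{0,\dots,p-1\}$. Thus the following conditions are first-order. In both, $p$ is required to be a modulus and $r<p$.
\begin{itemize}[leftmargin=2em]
\item $\Read(n,p,r)$: we have $L\le n\le m-L$, and $W_L(n)$ meets precisely the classes modulo $p$ other than $-r$.
\item $\Res(x,p,r)$: with $s=s(\eta)$, there are $x_1,\dots,x_s$ with sum $x$, and $r_1,\dots,r_s<p$ with sum congruent to $r$ modulo $p$, such that each $i$ satisfies either $x_i=r_i\in\{0,1\}$ or
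\[
\exists n,n',t,t'\ \big[\Read(n,p,t)\wedge\Read(n',p,t')\wedge n'+x_i=n\wedge t'+r_i\equiv t\ (\mathrm{mod}\ p)\big].
\]
\end{itemize}

If $\Read(n,p,r)$ holds and $h\in W_L(n)$, then $n+h$ is a prime greater than $p$, so $h\not\equiv-n\pmod p$. The only class missed by the window is $-r$, and hence $n\equiv r\pmod p$. It follows that $\Res(x,p,r)$ always implies $x\equiv r\pmod p$.

Apply Lemma~\ref{lem:window} with $m$ in place of $N$, and let $\cQ$ be the set of primes that it provides. For $p\in\cQ$, at least $\eta m$ numbers $n\le m$ satisfy $\Read(n,p,r)$ for some $r$. By Lemma~\ref{lem:cover}, every $x\le m$ then satisfies $\Res(x,p,r)$ for some $r$.

Now consider the formula stating that $x,y,z\le m$ and
\[
\forall p,r,r',r''\ \big[\Res(x,p,r)\wedge\Res(y,p,r')\wedge\Res(z,p,r'')\rightarrow rr'\equiv r''\ (\mathrm{mod}\ p)\big].
\]
It holds whenever $x,y,z\le m$ and $xy=z$. Conversely, if it holds, then every $p\in\cQ$ divides $xy-z$. For large $m$,
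\[
|xy-z|\le m^2<2^{(\log m)^2}\le\prod_{p\in\cQ}p,
\]
and so $xy=z$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:primes} and~\ref{thm:dense}, given Lemmas~\ref{lem:window} and~\ref{lem:subset}]
Put $m_3=N$ and $m_{i-1}=\lfloor(\log m_i)^C\rfloor$ for $i=3,2,1$. These functions tend to infinity, are at most $N$ for large $N$, and satisfy $m_0=O((\log\log\log N)^C)$. By Proposition~\ref{prop:base}, multiplication is definable up to $m_0$. Three applications of Proposition~\ref{prop:lift} show that it is definable up to $N$, say by $\theta(x,y,z;\bw)$.

Let $\mathrm{Rec}(\bw)$ state that, for all $x,z$ and all $y$ other than the largest element,
\[
\theta(x,0,z;\bw)\leftrightarrow z=0
\qquad\text{and}\qquad
\theta(x,y+1,z;\bw)\leftrightarrow\exists z'\,\big(\theta(x,y,z';\bw)\wedge z'+x=z\big).
\]
By induction on $y$, this holds exactly when $\theta(x,y,z;\bw)$ defines $xy=z$ in $\cA_N$. So the parameter-free formula $\exists\bw\,(\mathrm{Rec}(\bw)\wedge\theta(x,y,z;\bw))$ defines multiplication in $\cA_N$ for all large $N$. Each of the finitely many remaining structures can be recognised by its size and handled by an explicit table. We obtain a formula $\theta^*$ that works for every $N$.

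Let $\theta^*_{\le z}$ be the result of bounding every quantifier of $\theta^*$ by $z$. Evaluating it in $\langle\N;+,A\rangle$ at $x,y\le z$ amounts to evaluating $\theta^*$ in $\cA_z$. Thus we may take $\mu(x,y,z)$ to be
\[
\big(z=0\wedge(x=0\vee y=0)\big)\vee\big(x\le z\wedge y\le z\wedge\theta^*_{\le z}(x,y,z)\big).\qedhere
\]
\end{proof}

\section{Rudimentary relations and sparser sets}\label{sec:classes}

\begin{proof}[Proof of Corollary~\ref{cor:classes}]
The primality of $x$ is expressible from multiplication with quantifiers bounded by $x$, which gives one inclusion in each part.

For the converse in~(a), we use the standard fact that polynomial bounds on quantifiers are unnecessary: for every rudimentary relation $S$ there is a formula $\psi$ such that $S(x_1,\dots,x_j)$ holds if and only if $\psi(x_1,\dots,x_j)$ holds in $\langle\{0,\dots,N\};+,\times\rangle$, where $N=x_1+\dots+x_j$ and the operations are read as ternary relations; see~\cite{Har} and~\cite[\S3]{Sch}. Bound the quantifiers of $\psi$ by $x_1+\dots+x_j$ and replace $\times$ by $\mu$.

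For~(b), Theorem~\ref{thm:dense} allows us to replace the built-in multiplication by a formula of $\FO[+,\PP]$. The languages definable in $\FO[+,\times]$ are those in $\mathsf{DLOGTIME}$-uniform $\AC^0$ by~\cite{BIS,Imm}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Choose integers $m_k\ge k$, for $k\ge1$, such that $m_{k+1}\ge2k^2m_k$ and $\xi(N)\ge k^3$ for all $N\ge m_k$. Let $A$ consist of the primes that lie in none of the intervals $(m_k,k^2m_k]$.

Suppose that $m_k<N\le m_{k+1}$ with $k$ large. The set $A$ contains all primes in $(m_k/2,m_k]$, and if $N>2k^2m_k$ it contains all primes in $(N/2,N]$. In either case it has $\gg N/(k^2\log N)$ elements up to $N$. This gives the required lower bound.

Take a proper elementary extension of $\langle\Z;\le,+,\times,A,k\mapsto m_k\rangle$ and an infinite positive element $k$ of it. Put $m=m_k$ and $z=km$. Let $I$ and $J$ be the smallest convex additive subgroups containing $m$ and $z$, respectively. Then $k,m\in I$ and $z\notin I$. Every element of $J$ is less than $k^2m$, so $A\cap J\subseteq I$.

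The group $J/I$ is torsion-free because $I$ is convex, and it is divisible by division with remainder. It is thus a vector space over $\Q$, and there is a homomorphism $\lambda\colon J\to\Q$ that vanishes on $I$ and has $\lambda(z)=1$. Let $e$ be the largest factorial not exceeding $m$. This is a non-zero element of $I$ that is divisible by every standard positive integer. The map
\[
x\longmapsto x+\lambda(x)e
\]
is an automorphism of the group $J$, with inverse $x\mapsto x-\lambda(x)e$. It fixes $I$ pointwise and preserves each coset of $I$, so it preserves both the order and $A$.

The truth of a bounded formula in the language of $\langle\N;+,A\rangle$ at non-negative elements of $J$ depends only on the structure induced on $J$. Hence any such formula that holds at $(k,m,z)$ also holds at $(k,m,z+e)$, and it cannot define multiplication.
\end{proof}

\section{Proof of Lemma~\ref{lem:window}}\label{sec:window}

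We sieve each window twice. The sieve for the large primes is the same for all windows, and we control it by a variance estimate of the kind introduced by Friedlander~\cite{Fri}; see also~\cite[Chapter~6]{FI}. The sieve for the small primes is adapted to the individual window. The principle that only a set of moduli with bounded reciprocal sum can misbehave is familiar from the large sieve and from Tao's entropy decrement argument~\cite{Tao}.

We use Mertens' estimates freely, and we write $\omega(d)$ for the number of prime factors of a squarefree number $d$. The following form of Selberg's sieve will be used three times.

\begin{lemma}\label{lem:selberg}
Let $R$ exceed a suitable absolute constant, let $\kappa\ge1$, and put $D=R^{3\kappa}$. Let $\cQ$ be a set of primes not exceeding $R$. For $p\in\cQ$, let $\Omega_p$ be a non-empty proper subset of $\Z/p\Z$ with at most $\kappa$ elements. For a squarefree product $d$ of primes in $\cQ$, let $\Omega_d$ be the set of classes modulo $d$ that lie in $\Omega_p$ for all $p\mid d$. Then there are real numbers $\lambda_d$, indexed by such $d\le D$, with $\lambda_1=1$ and $|\lambda_d|\le1$, for which the periodic function
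\[
\nu(n)=\Big(\sum_{d\le D}\lambda_d\mathbf 1_{n\in\Omega_d}\Big)^2=\sum_{d,e\le D}\lambda_d\lambda_e\mathbf 1_{n\in\Omega_{\lcm(d,e)}}
\]
has mean value at most $2\prod_{p\in\cQ}(1-\#\Omega_p/p)$.
\end{lemma}

Note that $\nu\ge0$, and that $\nu(n)=1$ if $n$ lies in none of the $\Omega_p$.

\begin{proof}
Selberg's optimal weights~\cite[Theorem~7.1]{FI} satisfy $\lambda_1=1$ and $|\lambda_d|\le1$, and they give the mean value $1/G$, where
\[
G=\sum_{d\le D}\prod_{p\mid d}\frac{\#\Omega_p}{p-\#\Omega_p}
\]
and $d$ runs over squarefree products of primes in $\cQ$. Form a random such product $d$ by including each $p\in\cQ$ independently with probability $\#\Omega_p/p$. Then
\[
\Pr(d\le D)=G\prod_{p\in\cQ}\Big(1-\frac{\#\Omega_p}p\Big)
\qquad\text{and}\qquad
\EE\log d\le\kappa\sum_{p\le R}\frac{\log p}p\le\tfrac12\log D.
\]
By Markov's inequality, $\Pr(d\le D)\ge1/2$.
\end{proof}

Let $K\ge3$ be an integer, to be fixed at the end in terms of $\delta$, and put
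\[
\ell=\log N,\qquad Y=\ell^K,\qquad L=\lfloor Y^{100}\rfloor,\qquad R=N^{1/30}.
\]
Thus $C=100K$. In this section $N$ is large in terms of $A$ and $K$, and \emph{all implied constants are absolute}. In particular, they do not depend on $K$.

Apply Lemma~\ref{lem:selberg} to the primes in $(Y,R]$, with $\kappa=1$ and $\Omega_p=\{0\}$. The resulting weight has the form $\nu(n)=\sum_dc_d\mathbf 1_{d\mid n}$, where $d\le N^{1/5}$ runs over squarefree products of primes in $(Y,R]$, and
\begin{equation}\label{eq:coefficients}
|c_d|\le3^{\omega(d)},\qquad\sum_d|c_d|\le N^{1/5}.
\end{equation}
It equals $1$ at every prime greater than $R$. Its mean value $V=\sum_dc_d/d$ satisfies
\begin{equation}\label{eq:V}
0\le V\le2\prod_{Y<p\le R}\Big(1-\frac1p\Big)\ll\frac{\log Y}{\ell}.
\end{equation}
The next lemma shows that, in most intervals of length $L$, this weight is evenly spread over the classes to a small modulus.

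\begin{lemma}\label{lem:variance}
Let $q\ge1$ have no prime factor greater than $Y$, let $b\in\Z/q\Z$, and put
\[
\Delta(n;q,b)=\sum_{\substack{1\le h\le L\\ h\equiv b\ (\mathrm{mod}\ q)}}\nu(n+h)-\frac{VL}q.
\]
Then $\sum_{n=1}^N|\Delta(n;q,b)|\ll NL^{1/2}\ell^8$.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the arithmetic progression over which $h$ runs, and let $H=\#\mathcal H=L/q+O(1)$. Then
\[
\Delta(n;q,b)=\sum_dc_d\varepsilon_d(n)+O(1),\qquad\text{where}\quad\varepsilon_d(n)=\#\{h\in\mathcal H:d\mid n+h\}-\frac Hd.
\]
Every $d$ in the sum is coprime to $q$, so $|\varepsilon_d(n)|\le1$.

Fix $d$ and $d'$, and let $g=\gcd(d,d')$. The conditions $d\mid n+h$ and $d'\mid n+h'$ determine one class of $n$ modulo $\lcm(d,d')$ if $h\equiv h'\pmod g$, and they are incompatible otherwise. The mean value of the periodic function $\varepsilon_d\varepsilon_{d'}$ is therefore
\[
\frac1{\lcm(d,d')}\sum_{h\in\mathcal H}\Big(\#\{h'\in\mathcal H:h'\equiv h\ (\mathrm{mod}\ g)\}-\frac Hg\Big).
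\]
As $g$ is coprime to $q$, each summand has absolute value at most $1$. The period is at most $N^{2/5}$, so
\[
\Big|\sum_{n=1}^N\varepsilon_d(n)\varepsilon_{d'}(n)\Big|\le\frac{NL}{\lcm(d,d')}+N^{2/5}.
\]
Together with~\eqref{eq:coefficients}, this yields
\[
\sum_{n=1}^N\Big(\sum_dc_d\varepsilon_d(n)\Big)^2\le NL\prod_{p\le R}\Big(1+\frac{3+3+9}p\Big)+N^{4/5}\ll NL\ell^{15}.
\]
The lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:window}]
Let $I$ be the set of integers in $[R,N-L]$, and note that $R\ge L\ge Y$. For $n\in I$, let $S(n)$ be the set of odd primes $p\le Y$ that $W_L(n)$ does not reveal, and put
\[
\sigma(n)=\sum_{p\in S(n)}\frac1p.
\]

\emph{Sieving one window.} Fix $n\in I$. For every prime $p\le Y$, the window avoids the class $-n$ modulo $p$, and for $p\in S(n)$ it avoids at least one further class. Let $\Omega_p$ consist of two avoided classes if $p\in S(n)$, and let $\Omega_p=\{-n\}$ otherwise. Apply Lemma~\ref{lem:selberg} to the primes up to $Y$, with $Y$ in place of $R$ and $\kappa=2$. We get a weight $\nu_n$ that equals $1$ on $W_L(n)$. Since $1-2/p\le(1-1/p)^2$, its mean value $V_n$ satisfies
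\begin{equation}\label{eq:Vn}
V_n\le2\prod_{p\le Y}\Big(1-\frac1p\Big)\prod_{p\in S(n)}\Big(1-\frac1p\Big)\ll\frac{e^{-\sigma(n)}}{\log Y}.
\end{equation}

The function $\nu_n$ is a sum of at most $Y^{12}$ terms $\lambda_d\lambda_e\mathbf 1_{\Omega_q}$, where $q=\lcm(d,e)\le Y^{12}$. Let $\Delta(n)$ be the sum of $|\Delta(n;q,b)|$ over all $q\le Y^{12}$ with no prime factor greater than $Y$ and all $b\in\Z/q\Z$. Splitting each $\Omega_q$ into its residue classes, we find
\[
\#W_L(n)\le\sum_{h=1}^L\nu(n+h)\nu_n(h)\le LVV_n+Y^{12}\Delta(n).
\]
The factors $\log Y$ in~\eqref{eq:V} and~\eqref{eq:Vn} cancel. So there is an absolute constant $B\ge1$ with
\begin{equation}\label{eq:one window}
\#W_L(n)\le Be^{-\sigma(n)}\frac L\ell+Y^{12}\Delta(n)\qquad(n\in I).
\end{equation}

\emph{Averaging over the windows.} The sum defining $\Delta(n)$ has at most $Y^{24}$ terms, and its range does not depend on $n$. By Lemma~\ref{lem:variance},
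\[
\sum_{n\in I}Y^{12}\Delta(n)\ll Y^{36}NL^{1/2}\ell^8\le NY^{94}=o(NL/\ell).
\]
On the other hand, every element of $A\cap[R+L,N-L]$ is counted by exactly $L$ of the windows with $n\in I$. Hence $\sum_{n\in I}\#W_L(n)\ge(\delta-o(1))NL/\ell$ by~\eqref{eq:dense}. Put $\eta=\delta/(8B)$. Summing~\eqref{eq:one window} now gives
\[
\sum_{n\in I}e^{-\sigma(n)}\ge4\eta N.
\]
Every term is at most $1$, and the terms less than $2\eta$ contribute at most $2\eta N$. Writing $T=\log(1/(2\eta))$, we conclude that the set $I'=\{n\in I:\sigma(n)\le T\}$ has at least $2\eta N$ elements.

\emph{Choosing the moduli.} Call an odd prime $p\le Y$ \emph{bad} if $p\in S(n)$ for more than half of the $n\in I'$. Then
\[
\frac{\#I'}2\sum_{p\text{ bad}}\frac1p\le\sum_{n\in I'}\sigma(n)\le T\,\#I',
\]
so the bad primes have reciprocal sum at most $2T$. As $T$ depends only on $\delta$, we may fix $K$ so that $\log(K/2)\ge2T+2$. The primes in $(\ell^2,Y]$ have reciprocal sum $\log(K/2)+o(1)$. Those among them that are not bad thus have reciprocal sum at least $1$, and so there are at least $\ell^2$ of them. Each is at most $\sqrt L$ and is revealed by $W_L(n)$ for at least $\#I'/2\ge\eta N$ integers $n\in[L,N-L]$.
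\end{proof}

\begin{remark}\label{rem:location}
Let $\cQ$ be the set of primes given by Lemma~\ref{lem:window}. By double counting, at least $\eta N/2$ integers $n\in[L,N-L]$ have a window that reveals at least $\eta\,\#\cQ/2$ primes of $\cQ$. The product of these primes exceeds $N$, so no other $n'\in[L,N]$ has the same window. Thus a positive proportion of the integers up to $N$ are determined by the pattern of primes in the next $(\log N)^C$ positions.
\end{remark}

\section{Proof of Lemma~\ref{lem:subset}}\label{sec:subset}

We first find a small set all of whose subsets are uniformly definable. We then compress it, by a definable map, until it fills a positive proportion of an interval. In this section implied constants may depend on $\delta$, and
\[
\ell=\log N,\qquad k=\lfloor\sqrt{\log\ell}\rfloor.
\]

The first step follows Nieuwveld's idea~\cite{Nie} of comparing two blocks of consecutive primes. As in Hildebrand and Maier~\cite{HM}, an upper-bound sieve shows that such blocks have many different shapes. The combinatorial part is a weak form of a theorem of Frankl and Pach~\cite{FP}.

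\begin{lemma}\label{lem:shatter}
For all large $N$ there is a set $U\subseteq[1,\ell^2]$ of $k$ integers, every subset of which has the form $W_t(n)\cap W_{t'}(n')$ with $n+t\le N$ and $n'+t'\le N$.
\end{lemma}

\begin{proof}
Put $H=\lceil4k\ell/\delta\rceil$, so that $H\le\ell^2$ for large $N$. Let $\mathcal F$ be the family of $k$-element sets of the form $W_t(n)$ with $t\le H$ and $n+t\le N$. We claim that
\begin{equation}\label{eq:many}
\#\mathcal F>kH^{k-1}.
\end{equation}

List the elements of $A$ up to $N$ as $a_1<a_2<\cdots$. The differences $a_{j+k}-a_j$ have sum at most $kN$, so at most $\delta N/(4\ell)$ of them exceed $H$. By~\eqref{eq:dense}, there are therefore at least $\delta N/(2\ell)$ indices $j$ for which $\{a_{j+i}-a_j:1\le i\le k\}$ belongs to $\mathcal F$.

Fix $F\in\mathcal F$. Let $\kappa=k+1$ and $R=N^{1/(24\kappa)}$, so that $D=R^{3\kappa}=N^{1/8}$. Apply Lemma~\ref{lem:selberg} to the primes in $(H,R]$, with $\Omega_p=\{-h:h\in F\cup\{0\}\}$. This set has exactly $\kappa<p$ elements. The weight $\nu$ is a sum of at most $D^2$ terms, each bounded by $1$ and of period at most $D^2$. So the number of $n\le N$ for which $n+h$ is prime for all $h\in F\cup\{0\}$ is at most
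\[
R+\sum_{n=1}^N\nu(n)\le2N\prod_{H<p\le R}\Big(1-\frac1p\Big)^\kappa+O(N^{1/2})\le N\Big(\frac{O(\kappa\log H)}\ell\Big)^\kappa+O(N^{1/2}).
\]
Since $\kappa\log(\kappa\log H)=o(\log\ell)$, this is at most $N\ell^{-k-1+o(1)}$, uniformly in $F$. It follows that $\#\mathcal F\ge\ell^{k-o(1)}$. As $kH^{k-1}=\ell^{k-1+o(1)}$, we obtain~\eqref{eq:many}.

Now prune $\mathcal F$: as long as some $(k-1)$-element set lies in at least one but at most $k$ remaining members, delete those members. No $(k-1)$-element subset of $[1,H]$ is used twice, so by~\eqref{eq:many} a non-empty family $\mathcal F'$ remains. Every $(k-1)$-element subset of a member of $\mathcal F'$ lies in more than $k$ members.

Fix $U\in\mathcal F'$. As $\#U=k$, any element of any member of $\mathcal F'$ can be replaced by a number outside $U$ so that the result is again in $\mathcal F'$. Given $S\subseteq U$, start from $U$ and replace the elements of $U\setminus S$ one at a time. We reach $F\in\mathcal F'$ with $U\cap F=S$.
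\end{proof}

For the second step, we use the distance to the next element of $A$ as a hash function. Let $g_M(n)=\min W_M(n)$, which is undefined if the window is empty, and define the partial function
\[
f_{M,v,v'}(u)=g_M(u+v)+g_M(u+v').
\]
Its values lie in $[1,2M]$, and its graph is first-order definable with parameters $M,v,v'$.

\begin{lemma}\label{lem:hash}
There is $\gamma\in(0,1)$ such that the following holds for all large integers $M$. For every non-empty set $U\subseteq[1,e^{M/2}]$ of at most $M$ integers, there are $v,v'\le e^M$ such that $f_{M,v,v'}$ takes at least $\gamma\,\#U$ distinct values on $U$.
\end{lemma}

\begin{proof}
Let $X=\lfloor e^M\rfloor$, choose $v$ and $v'$ independently and uniformly from $\{1,\dots,X\}$, and write $g=g_M$ and $f=f_{M,v,v'}$. Put $\rho(d)=\prod_{p\mid d}p/(p-1)$.

\emph{Two estimates.} Uniformly in $d\ge1$ and $x\ge2$, the number of primes $p\le x$ with $p+d$ prime is $O(\rho(d)x/\log^2x)$; see~\cite[Corollary~3.14]{MV} for even $d$, the odd case being trivial. Hence, for distinct integers $a,b\in[0,X]$,
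\begin{equation}\label{eq:pairs}
\Pr(v+a\in A\text{ and }v+b\in A)\ll\frac{\rho(|a-b|)}{M^2}.
\end{equation}
We also have, for every interval $J\subseteq[1,X]$ of at most $2M$ integers,
\begin{equation}\label{eq:rho}
\sum_{d\in J}\rho(d)\le\sum_{d\in J}\rho(d)^2\ll M.
\end{equation}
Indeed, a number $d\le X$ has at most $M$ prime factors greater than $M$, and they contribute a bounded factor to $\rho(d)$. As $(p/(p-1))^2\le1+6/p$, we get $\rho(d)^2\ll\sum_{q\mid d}6^{\omega(q)}/q$, where $q$ runs over squarefree numbers with no prime factor greater than $M$. Each $q$ divides at most $2M/q+1$ elements of $J$. The sum of squares in~\eqref{eq:rho} is thus
\[
\ll M\prod_p\Big(1+\frac6{p^2}\Big)+\prod_{p\le M}\Big(1+\frac6p\Big)\ll M.
\]

\emph{The function is often defined.} Fix $u\in U$ and let $Z=\#W_M(u+v)$. For $1\le h\le M$, the bound~\eqref{eq:dense} gives
\[
\Pr(u+v+h\in A)\ge\frac\delta M-\frac{u+h}X\ge\frac\delta{2M}.
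\]
So $\EE Z\ge\delta/2$, while $\EE Z^2\le\EE Z+O(1)$ by~\eqref{eq:pairs} and~\eqref{eq:rho}. Therefore $\Pr(Z>0)\ge(\EE Z)^2/\EE Z^2\gg1$. By independence, $f(u)$ is defined with probability $\gg1$.

\emph{Collisions are rare.} Let $u<u'$ be elements of $U$ and put $d=u'-u$. For $|s|<M$, let $\pi_s$ be the probability that $g(u+v)$ and $g(u'+v)$ are both defined and $g(u'+v)-g(u+v)=s$. By independence, the probability that $f(u)$ and $f(u')$ are defined and equal is $\sum_{|s|<M}\pi_s\pi_{-s}$. Summing~\eqref{eq:pairs} over the at most $M$ possible values of $g(u+v)$ shows that
\[
\pi_s\ll\frac{\rho(|d+s|)}M\qquad(s\ne-d).
\]
By~\eqref{eq:rho}, the terms with $s\ne\pm d$ contribute
\[
\ll\frac1{M^2}\sum_{\substack{|s|<M\\ s\ne\pm d}}\big(\rho(|d+s|)^2+\rho(|d-s|)^2\big)\ll\frac1M.
\]
The terms with $s=\pm d$ occur only if $d<M$, and then they contribute at most $2\pi_d\ll\rho(2d)/M$. For fixed $u$, the expected number of $u'>u$ in $U$ with $f(u')=f(u)$ is therefore
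\[
\ll\frac{\#U}M+\frac1M\sum_{1\le d<M}\rho(2d)\ll1.
\]

Finally, let $r(x)=\#\{u\in U:f(u)=x\}$. We have shown that $\EE\sum_xr(x)\gg\#U$ and $\EE\sum_xr(x)^2\ll\#U$. The Cauchy--Schwarz inequality gives
\[
\EE\,\#f(U)\ge\frac{\big(\EE\sum_xr(x)\big)^2}{\EE\sum_xr(x)^2}\gg\#U,
\]
and some choice of $v,v'$ attains at least the expected value.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:subset}]
Take $U$ from Lemma~\ref{lem:shatter} and let $M_1=\lceil4\log\ell\rceil$. Then $U\subseteq[1,e^{M_1/2}]$ and $\#U=k\le M_1$. By Lemma~\ref{lem:hash}, there is a map $f_1=f_{M_1,v_1,v_1'}$ for which $U_1=f_1(U)\subseteq[1,2M_1]$ has between $\gamma k$ and $k$ elements.

Since $M_1=O(k^2)$, we have $2M_1\le e^{k/2}$ for large $N$. A second application of Lemma~\ref{lem:hash} gives a map $f_2=f_{k,v_2,v_2'}$ for which $E=f_2(U_1)\subseteq[1,2k]$ has at least $\gamma^2k$ elements. Put $\beta=\gamma^2/2$, and let $\chi(x;\bw)$ be the formula
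\[
\exists u\ \big[u\in W_t(n)\cap W_{t'}(n')\wedge x=f_2(f_1(u))\big]
\]
with parameters $\bw=(n,t,n',t',M_1,v_1,v_1',k,v_2,v_2')$. The evaluation of $f_2\circ f_1$ on $U$ involves only numbers of size $O(\ell^4)$, so it takes place inside $\cA_N$. Every subset of $E$ is the image under $f_2\circ f_1$ of a subset of $U$. By Lemma~\ref{lem:shatter}, it is defined by $\chi$ for suitable $n,t,n',t'$.
\end{proof}

\section{Discussion}

Nieuwveld~\cite{Nie} suggested that defining multiplication from $\PP$ would require finer knowledge of linear relations between primes, of the kind supplied by Dickson's conjecture. The proof above uses no lower bound for any configuration of primes other than~\eqref{eq:dense}. Its remaining number-theoretic ingredients are Mertens' estimates, upper-bound sieves, and the fact that a prime is not divisible by a smaller prime. The last fact is what lets a formula compute with the particular numbers it is given, rather than with encoded copies of them.

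We have not tried to optimise the exponent in Lemma~\ref{lem:window}. It would be interesting to know the least $C$ for which the conclusion of Remark~\ref{rem:location} holds for $\PP$. Also, the sets in Proposition~\ref{prop:sharp} fail only because they have long gaps. Our results do not say what happens for a set of primes whose counting function is regular but smaller, for example of order $N/\log^2N$.

Finally, Theorem~\ref{thm:primes} controls the range of the quantifiers, but our formula has many quantifier alternations. It therefore does not decide whether the $\exists^*\forall^*$-fragment of $\FO(\N;+,\PP)$ is undecidable, as expected in~\cite{Nie}.

\end{document}
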